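\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newcommand{\F}{{\mathcal F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Wild ramification and the divisibility\\
of Frobenius eigenvalues of a lisse sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an Ax--Katz theorem for lisse $\ell$-adic sheaves of any rank and
any monodromy on the complement of a hypersurface in $\bP^n$ over a finite
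field. The Frobenius eigenvalues on the compactly supported cohomology of an
integral sheaf of rank $r$ have $q$-adic valuation at least $n/\delta-r$,
where $\delta$ is the degree of a divisor bounding the conductor.
On the affine space we prove a finer bound and an estimate for the Newton polygon.
\end{abstract}

The wild ramification of a lisse sheaf at the boundary governs its Euler
number. This is the Grothendieck--Ogg--Shafarevich formula on a curve. It was
extended to surfaces by Saito \cite{Sa}, and to any dimension by Saito
\cite{Sa2} using the singular support of Beilinson \cite{Be}.
Over ${\mathbf F}_q$, the Euler number counts the Frobenius eigenvalues on
cohomology with signs, and Deligne's theorem \cite{WII} bounds their complex
absolute values. We show that the ramification also bounds their $p$-adic
absolute values, and that the ramification in codimension one is enough for this.

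Such bounds are classical in rank one. By Ax \cite{Ax} and Katz \cite{Ka},
the number of common zeros of polynomials of degrees $e_i\le d$ in $n$
variables has $q$-adic valuation at least $(n-\sum e_i)/d$.
Esnault--Katz \cite{EKa} and Wan--Zhang \cite{WZ} prove versions for each
cohomology group. Exponential sums are treated by Adolphson--Sperber
\cite{AS,AS2}, characters of order a power of $p$ by Liu--Wei \cite{LW}, and
finite characters on arbitrary curves by Kramer-Miller \cite{KM}.
These estimates rest on explicit formulas for Frobenius in rank one.
For a general integral sheaf in dimension $n$, Deligne's integrality theorem
\cite{Int} gives no divisibility in degree $n$.

In this article we treat arbitrary lisse sheaves. Let $\F$ have rank $r$, and
assume that it is integral, or irreducible with determinant of finite order.
Let $\alpha$ be an eigenvalue of Frobenius on its compactly supported
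cohomology and normalize the valuation by $v_q(q)=1$.
If $\F$ is lisse on $\bA^n$ and no more ramified than the Artin--Schreier
sheaf of a polynomial of degree $d$, we prove in Theorem \ref{thmA} that
\[
v_q(\alpha)\ \ge\ \frac nd-\frac{r-1}2 .
\]
The same theorem bounds a Newton polygon, and Corollary \ref{corAK} is the
Ax--Katz theorem with coefficients in $\F$. If $\F$ is lisse on the complement
of any hypersurface of $\bP^n$, with conductor bounded by a divisor of degree
$\delta$ in the sense of Definition \ref{dfram}, we prove in Theorem \ref{thmB} that
\[
v_q(\alpha)\ \ge\ \frac n\delta-r .
\]
Nothing is assumed on $p$, on the singularities of the hypersurface, or on
non-degeneracy of the ramification. Corollary \ref{corCW} is a
Chevalley--Warning theorem for non-abelian Galois coverings.
The constant $(r-1)/2$ is the one found for stalks by V.~Lafforgue \cite{La}
and Drinfeld--Kedlaya \cite{DK}.

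By Example \ref{exsharp}, the terms $n/d$ and $n/\delta$ cannot be increased in
general, and a loss linear in $r$ is necessary. We do not determine the best
coefficient of $r$. A tame component is counted in $\delta$ with multiplicity
$p/(p-1)$, and we do not know whether $1$ would do.

The proof uses the crystalline companion of $\F$, whose existence is a theorem
of Kedlaya \cite{Ke2}. Nothing explicit is known about its Frobenius, and two
arguments replace this knowledge. First, we bound its radius of overconvergence
from below. As in \cite{Sa}, the ramification is measured on curves. The
estimates of Dwork--Robba \cite{DR} carry the information from the curves to the
generic points of the boundary, and Frobenius descent, as in Christol--Dwork
\cite{CD}, then extends the companion as far as Dwork's splitting function
extends in rank one. Second, we replace an eigenvector of the Dwork operator
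by its Wronskians. They are sections of the determinant, which has a norm
invariant under Frobenius, and the Schwarz lemma applies to them.

Section 1 contains the definitions and the results that we quote.
In Section 2 we introduce the Dwork operator and extend the companion in
Proposition \ref{prext}. We compare volumes of lattices with Wronskians in
Section 3.1 and estimate the Dwork operator in Proposition \ref{prmain} in
Section 3.2. The theorems are deduced in Section 3.3.

\tableofcontents

\section{Summary on ramification and companions}

Let $k={\mathbf F}_q$ with $q=p^a$, and let $\ell\ne p$. Fix any isomorphism
$\overline\Q_\ell\simeq\overline\Q_p$. Put $v(p)=1$, $|x|=p^{-v(x)}$ and
$v_q=v/a$, and fix compatible powers $p^t\in\overline\Q_p$ for $t\in\Q$.
A sheaf is a lisse $\overline\Q_\ell$-sheaf. Its \emph{breaks} at a boundary
point of a curve are taken in the upper numbering, so that they are $0$ in the
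tame case. We write ${\mathcal L}(f)$ for the Artin--Schreier sheaf of $f$.

\begin{df}\label{dfram}
{\rm 1.} Let $d_1,\dots,d_n\ge1$ be rational numbers. A sheaf $\F$ on $\bA^n_k$
has \emph{degree at most $(d_1,\dots,d_n)$} if, for every morphism
$\gamma=(g_1,\dots,g_n)\colon\bA^1_{\bar k}\to\bA^n$, the breaks of
$\gamma^*\F$ at $\infty$ are at most $\max_jd_j\deg g_j$, where constants have
degree $0$. If all $d_j$ equal $d$, we say \emph{degree at most $d$}.

{\rm 2.} Let $D\subset\bP^n_k$ be a non-empty reduced hypersurface with
geometric irreducible components $D_i$, and let $c_i\ge p/(p-1)$ be rational
numbers. A sheaf on $\bP^n\setminus D$ has \emph{conductor at most
$\sum c_iD_i$} if, on every line in a dense open subset ${\mathbf G}$ of the
Grassmannian over $\bar k$, its breaks at the points of $D_i$ are at most
$c_i-1$. We put $\delta=\sum c_i\deg D_i$.

{\rm 3.} A sheaf is \emph{non-negative} if the determinant of Frobenius at every
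closed point, on every irreducible constituent, has valuation $\ge0$.
\end{df}

The sheaf ${\mathcal L}(f)$ has degree at most $d$ if $\deg f\le d$.
Every sheaf on $\bA^n$ has degree at most some $d$ (see \cite{EKe}).
A general line is non-characteristic, so by \cite[Section 1]{Sa} the condition
in 2 holds as soon as $\sum c_iD_i$ is at least the total dimension divisor.
Since only the largest break matters, a smaller divisor usually suffices.

A sheaf is \emph{integral} if its Frobenius eigenvalues at closed points are
algebraic integers. It is then non-negative, and the eigenvalues on its
compactly supported cohomology are algebraic integers \cite{Int}. As the
isomorphism $\overline\Q_\ell\simeq\overline\Q_p$ is arbitrary, our bounds are
then statements of divisibility.

On a smooth geometrically connected variety, an irreducible sheaf is the twist
by a constant $b^{\deg}$ of a sheaf with determinant of finite order
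\cite[1.3.4]{WII}. It is non-negative if and only if $v(b)\ge0$.
After a finite extension of $k$, its constituents are conjugate to each other.
Hence non-negativity is preserved by such an extension.

\begin{thm}[{\cite[Introduction, first theorem, (vi)]{Ke2}}]\label{thmKe}
Let $\F$ be an irreducible sheaf with determinant of finite order on a smooth
connected scheme over $k$. There is an overconvergent $F$-isocrystal $\E$ with
coefficients in $\overline\Q_p$, irreducible with determinant of finite order,
having the same characteristic polynomial of Frobenius as $\F$ at every closed point.
\end{thm}

We call $\E$ the companion of $\F$. We refer to \cite{Ke1} for the formalism
of coefficients.

We use three facts in one variable. The generic radius of convergence of a
differential module on an annulus is a continuous function of the radius of the
circle \cite{CD}. An overconvergent $F$-isocrystal on a curve has breaks at
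each boundary point, which satisfy the Grothendieck--Ogg--Shafarevich formula;
if $b$ is the largest one and $z$ is a local parameter, the generic radius of
convergence on $|z|=\rho$ is $\rho^{1+b}$ for $\rho$ close to $1$ \cite{CM}.
Finally, let $m$ be a vector in a differential module of rank $r$ at the
generic point of a circle, with radius of convergence at least $R$. The theorem
of Dwork--Robba \cite{DR}, applied to the submodule generated by $m$, gives
for $\partial=d/dz$ and $l\ge1$
\begin{equation}\label{eqDR}
\frac{\partial^lm}{l!}=\sum_{i<r}g_{l,i}\,\partial^im,
\qquad |g_{l,i}|\le l^{\,r-1}R^{\,i-l}.
\end{equation}

The next lemma is well known.

\begin{lm}\label{lmbreak}
On a dense open subscheme of $\bP^1$ over a finite field, a sheaf and an
overconvergent $F$-isocrystal with the same characteristic polynomials have the
same breaks at every boundary point $x$.
\end{lm}

\begin{proof}
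We may assume that the boundary points are rational. Twist both objects by the
Artin--Schreier character of a function with a pole of order $N_y$ prime to $p$
at each boundary point $y$. Take $N_y$ larger than all breaks for $y\ne x$, and
$N=N_x$ different from all breaks. The twists have the same $L$-function, hence
the same Euler number. Therefore $\sum_i\max(b_i,N)$, the sum over the breaks
at $x$, is the same for both objects. Applying this after Kummer coverings
ramified at $x$, we get the equality for a dense set of real $N>0$.
It determines the breaks.
\end{proof}

\section{The radius of overconvergence}

\subsection{Affinoids and the Dwork operator}

Until the end of Section 3.2, $\F$ is an irreducible sheaf of rank $r$ with
determinant of finite order on $U$, and we are in one of the following cases.
\begin{itemize}
\item[(A)] $U=\bA^n$, and $\F$ has degree at most $(d_1,\dots,d_n)$.
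\item[(B)] $U=\bP^n\setminus D$, and $\F$ has conductor at most $\sum c_iD_i$.
Each $D_i$ is defined over $k$ and is not a coordinate hyperplane. The lines in
${\mathbf G}$ meet $D$ transversely. The coordinate vertices are not in $D$, and
a general line through each of them belongs to ${\mathbf G}$.
\end{itemize}
The conditions on the position in (B) can be achieved by shrinking
${\mathbf G}$, extending $k$ and choosing general coordinates. In (B) we use
homogeneous coordinates $x_0,\dots,x_n$ and the affine chart $x_0=1$, and we
choose homogeneous equations $f_i$ over $W(k)$ lifting those of $D_i$.

Let $K$ be a finite extension of $\Q_p$ containing $W(k)$ and $\mu_p$, over which
the companion $\E$ is defined. We enlarge $K$ whenever we need finitely many
further scalars. Let $X$ be the analytic space of
$\bA^n_{W(k)}\otimes_{\Z_p}K$ or of $\bP^n_{W(k)}\otimes_{\Z_p}K$.
It is a disjoint union of $a$ copies of the affine or projective space.
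The Frobenius of $W(k)$ and $x_j\mapsto x_j^p$ define a morphism
$\varphi\colon X\to X$ over $K$. It permutes the copies cyclically and is the
quotient by $H=\mu_p^n$. The vector fields $\theta_j=x_j\partial/\partial x_j$,
$1\le j\le n$, are regular on $X$ and satisfy
\begin{equation}\label{eqth}
\theta_j\varphi^*=p\,\varphi^*\theta_j.
\end{equation}

For a rational number $s>0$, define an affinoid $X_s\subset X$ by
\[
|x_j|\le p^{s/d_j}\ \ (1\le j\le n)\quad\text{in (A)},\qquad
\prod_i\|f_i\|^{c_i}\ge p^{-s}\quad\text{in (B)},
\]
where $\|f_i\|=|f_i|/\max_j|x_j|^{\deg f_i}$. Put $\sigma=1/(p-1)$.
For $s<\sigma$, we have $\varphi^{-1}(X_{ps})=X_s$. In (B) this follows from
$\varphi^*f_i\equiv f_i^p\bmod p$ and $ps/c_i<1$.

We define a finite subset $\Sigma_s\subset X_s$. In (A), it consists of the Gauss
points of the polydiscs. In (B), there is one point for each copy and each $i$.
Put $\tau=p^{s/c_i}$ and let $R$ be the local ring of $\cO_K[x_1,\dots,x_n]$
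at the generic point of $D_i$ in the closed fiber. The point is defined by the
discrete valuation ring obtained by localizing
\begin{equation}\label{eqdvr}
R[y]/(f_iy-\tau)
\end{equation}
at the generic point of $D_i\times\bA^1$. At this point, all $|x_j|$ are $1$,
$|f_i|=|\tau|$, and the other $f_{i'}$ are units.

The supremum of a function on $X_s$ is attained on $\Sigma_s$. This is clear in
(A). In (B), take $e$ such that $f=\prod f_i^{ec_i}$ is a polynomial. The Veronese
ring of $\cO_K[x_0,\dots,x_n]$ in degree $\deg f$, modulo $f-p^{es}$, defines a flat
affine formal model of a copy of $X_s$. Its closed fiber is the cone over $f=0$.
The supremum is attained above the generic points of this cone, and these
points form $\Sigma_s$. For $\xi\in\Sigma_s$, let $K_\xi$ be the completed residue
field and $\cO_\xi$ its valuation ring, which is discrete. The ring of the
copy of $X_s$ containing $\xi$ injects into $K_\xi$.

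Let $A$ be the union of the rings of the $X_s$ for $s>0$. Overconvergent
$F$-isocrystals on $U$ with coefficients in $K$ are the same as finite projective
$A$-modules $M$ with an integrable connection and a horizontal isomorphism
$\varphi^*M\simeq M$ \cite[2.5]{Ber}. We let $M$ be the module of the
\emph{dual} of $\E$, and write $\varphi^*\colon M\to M$ for the resulting
semilinear map. It satisfies \eqref{eqth}. For some $N\ge1$, the module
$(\det M)^{\otimes N}$ has a basis $\varepsilon$ with
$\varphi^*\varepsilon=\varepsilon$.

The group $H$ acts on $M\simeq\varphi^*M$, and the invariants are the image of
$\varphi^*$. Define the Dwork operator $\psi\colon M\to M$ by
\begin{equation}\label{eqpsi}
\varphi^*\psi={\rm Av},\qquad {\rm Av}=p^{-n}\sum_{\zeta\in H}\zeta .
\end{equation}
For any sheaf $\F$ on $\bA^n$, let $S_m^*$ be the sum of the traces of Frobenius
at the points of $({\mathbf F}_{q^m}^\times)^n$ and put
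\begin{equation}\label{eqC}
C(\F,T)=\exp\Bigl(-\sum_{m\ge1}\frac{S^*_m}{(q^m-1)^n}\frac{T^m}m\Bigr).
\end{equation}

\begin{lm}\label{lmtr}
{\rm 1.} Let $\alpha$ be a reciprocal zero or pole of $L(U,\F,T)$. There are a
subset $I\subset\{1,\dots,n\}$ and a non-zero $m\in M$, vanishing on $x_j=0$ for
$j\in I$, such that $\psi m=\lambda m$ and $v_q(\alpha)=n-|I|+v(\lambda)$.

{\rm 2.} In case {\rm (A)}, $\psi$ is nuclear and $\det(1-T\psi)=C(\F,T^a)$.
\end{lm}

\begin{proof}
We regard $U$ as a scheme over ${\mathbf F}_p$.

1. The trace formula of Monsky and \'Etesse--Le Stum \cite{Mo,ELS} reads
\[
L(U,\F,T^a)=\prod_{j=0}^n\det(1-T\Psi_j\mid M\otimes\Omega^j)^{(-1)^{j+1}}.
\]
Here $\Psi_j$ is the nuclear operator defined by the trace of $\varphi$, so that
$\Psi_j(m\,d\log x_I)=p^{n-j}\psi(m)\,d\log x_I$. Hence an $a$-th root of $\alpha$
is the eigenvalue of a non-zero regular form $\sum_Im_I\,d\log x_I$. The coefficient
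$m_I$ is its contraction with the $\theta_j$, $j\in I$. So it belongs to $M$ and
vanishes on $x_j=0$ for $j\in I$. Take a non-zero $m_I$.

2. We have $\Psi_0=p^n\psi$. By Dwork's trace formula \cite{Dw},
$(p^m-1)^n\Tr(\psi^m)$ is the sum of the traces of Frobenius at the
${\mathbf F}_{p^m}$-valued points of the torus ${\mathbf G}_{m,k}^n$. It equals
$aS^*_{m/a}$ if $a\mid m$, and $0$ otherwise.
\end{proof}

\subsection{Restriction to curves}

We say that $M$ \emph{extends to $X_s$} if it comes from a finite projective
module $M_s$ with integrable connection on $X_s$, if $\varepsilon$ is a basis on
$X_s$, and if the Frobenius isomorphism is defined on $X_{s/p}$. This holds for
small $s$. Writing $M_s$ as a direct summand of a free module, we obtain norms
$|m|(\xi)$ on its fibers and a Banach norm $\max_{\xi\in\Sigma_s}|m|(\xi)$.

\begin{lm}\label{lmcurve}
Assume that $s<\sigma$ and that $M$ extends to $X_s$. There is a constant $C$
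such that the operator $\binom{\theta_j}{l}$ on $M_s$ has norm at most
$C\,l^{r-1}p^{sl}$ for every $j$ and $l\ge1$.
\end{lm}

\begin{proof}
We define test curves $\gamma$ in $X$, with a coordinate $z$ and points $\eta_t$
for $0<t\le s$, over unramified extensions of $K$.

In (A), $\gamma(z)=(a_1z^{u_1},\dots,a_nz^{u_n})$ in one of the copies, where the
$a_j$ are Teichm\"uller units and the $u_j$ are positive integers. Put
$h=\max d_ju_j$ and let $\eta_t$ be the generic point of $|z|=p^{t/h}$.

In (B), $\gamma$ is a line on which $z=x_j$ varies and the other coordinates are
Teichm\"uller units. We require that its reduction is in ${\mathbf G}$, and we mark
a root $z_0$ of some $f_i$ with $|z_0|=1$. By transversality, $|f_i|=|z-z_0|$
on the residue disc of $z_0$, and the other $f_{i'}$ are units there. Let $\eta_t$
be the generic point of $|z-z_0|=p^{-t/c_i}$.

In both cases, $\varphi(\gamma(z))=\gamma'(z^p)$ for a test curve $\gamma'$, and
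$z\mapsto z^p$ sends $\eta_{t/p}$ to $\eta_t$. In (B) we use here that
$z_0^p\equiv z_0'\bmod p$ and $t/c_i<1$. The sequence $\gamma,\gamma',\gamma'',\dots$
is periodic. Let $\rho_\gamma(t)$ be the generic radius of convergence of
$\gamma^*M_s$ at $\eta_t$, divided by $|z|$. We claim that
\begin{equation}\label{eqrho}
\rho_\gamma(t)\ge p^{-t}\qquad(0<t\le s).
\end{equation}
For small $t$, this follows from Lemma \ref{lmbreak}, since the relevant breaks
of $\F$ are at most $h$ in (A) and at most $c_i-1$ in (B).

For $p^{-\sigma}<\rho\le1$, the map $z\mapsto z^p$ sends an open disc of relative
radius $\rho$ onto one of relative radius $\rho^p$, and is the quotient by $\mu_p$.
Suppose $\rho_{\gamma'}(t)>p^{-p\sigma}$. Then the horizontal sections of
$\gamma^*M_s$ near a generic point at $\eta_{t/p}$ are pull-backs on a disc
stable under $\mu_p$. So they are $\mu_p$-invariant on their whole disc of
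convergence, and they descend. Thus
$\rho_{\gamma'}(t)\ge\rho_\gamma(t/p)^p$.

Let $t_0\le s$ be maximal such that \eqref{eqrho} holds on $(0,t_0]$ for all
curves of the periodic sequence. If $t_0<s$, continuity gives
$\rho(t)>p^{-p\sigma}$ for these curves slightly beyond $t_0$, and the inequality
just proved extends \eqref{eqrho} beyond $t_0$. This proves the claim.

Let $m\in M_s$ and put $\theta=z\,d/dz$, so that $\binom\theta l=z^l\partial^l/l!$.
By \eqref{eqDR} and \eqref{eqrho}, we have at $\gamma(\eta_s)$
\begin{equation}\label{eqbin}
\Bigl|\binom\theta lm\Bigr|\le l^{\,r-1}p^{sl}\max_{i<r}|\theta^im|.
\end{equation}
It suffices to prove \eqref{eqbin} for $\theta=\theta_j$ at every
$\xi\in\Sigma_s$. For fixed $m$ and $l$, it involves the absolute values of finitely
many functions.

In (B), let $\xi$ correspond to $D_i$. The point $\gamma(\eta_s)$ reduces to the
generic point of $\{w\}\times\bA^1\subset D_i\times\bA^1$, where $w$ is the
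reduction of the marked point. We can take $w$ to be a general point of $D_i$.
The functions then have the same absolute values there as at $\xi$.

In (A), $\theta=\sum u_i\theta_i$. For general $a_i$, the absolute values at
$\gamma(\eta_s)$ are the Gauss norms of polyradius $(p^{su_i/h})_i$. So
\eqref{eqbin} holds for these norms. Let $u^0$ be a positive integral multiple of
$(1/d_i)_i$, and take for $u$ the sum of $p^eu^0$ and the $j$-th basis vector.
As $e\to\infty$, the polyradius tends to $(p^{s/d_i})_i$, while
$\sum u_i\theta_i$ tends to $\theta_j$ in the operator norm. We pass to the limit.
\end{proof}

\subsection{Descent by Frobenius}

We write $\Z_p[\theta]=\Z_p[\theta_1,\dots,\theta_n]$.

\begin{pr}\label{prext}
Let $0<s<\sigma$ be a rational number.

{\rm 1.} The module $M$ extends to $X_{ps}$.

{\rm 2.} The set $\Z_p[\theta]$ of operators on $M_s$ is bounded, and its closure
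contains ${\rm Av}$.
\end{pr}

\begin{proof}
The module extends to $X_{s/p^e}$ for large $e$. By induction, we may assume that
it extends to $X_s$.

Since $s<\sigma$, Lemma \ref{lmcurve} shows that
$P=\theta_j(\theta_j-1)\cdots(\theta_j-pl+1)$ has norm $<1$ for large $l$.
As $P$ is a monic polynomial in $\theta_j$, the set $\Z_p[\theta_j]$ is bounded,
and hence so is $\Z_p[\theta]$. As $P\equiv(\theta_j^p-\theta_j)^l\bmod p$, the
operator $\theta_j^p-\theta_j$ is topologically nilpotent. Therefore the limits
\[
e_u=\lim_{l\to\infty}\prod_j\bigl(1-(\theta_j-u_j)^{p-1}\bigr)^{p^l},
\qquad u\in\{0,\dots,p-1\}^n,
\]
exist. They are orthogonal idempotents with sum $1$, and $\theta_j-u_j$ is
topologically nilpotent on $e_uM_s$.

Let $Y\subset X_s$ be the affinoid where all $|x_j|$ and $\|f_i\|$ are $1$. The
$\theta_j$ have norm $\le1$ on the functions on $Y$, so they are power-bounded on
$M(Y)$ as well. We have $M(Y)=\bigoplus_ux^u\varphi^*M(Y)$ and
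\[
(\theta_j-u_j)(x^u\varphi^*m)=p\,x^u\varphi^*(\theta_jm).
\]
So the same limits define the projections of this decomposition, and
$\zeta\in H$ acts on $M(Y)$ as $\sum_u\zeta^ue_u$. The restriction $M_s\to M(Y)$
is continuous and injective. Thus the action of $H$ preserves $M_s$, and
${\rm Av}=e_0$. This proves 2.

The stabilizer in $H$ of a point of $X_s$ is generated by the subgroups $\mu_p$
fixing the coordinate hyperplanes through it. If $u_j\ne0$, then $\theta_j$ is
invertible on $e_uM_s$. As the vector field $\theta_j$ vanishes on $x_j=0$, so do
all sections in $e_uM_s$. Hence the $j$-th factor $\mu_p$ acts trivially on the
fibers along $x_j=0$. In (B), the same argument with $\sum\theta_j$ applies to
$x_0=0$ and the diagonal $\mu_p$.

Since the stabilizers act trivially on the fibers, $M_{ps}:=M_s^H$ is a
projective module on $X_{ps}=X_s/H$ with $\varphi^*M_{ps}=M_s$. The connection
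descends, because the invariant differential forms are pull-backs. The basis
$\varepsilon$ is invariant on $Y$, hence on $X_s$, and descends too. The
restriction of $M_{ps}$ to $X_s$ is $M_{s/p}^H=M_s$. This proves 1.
\end{proof}

\section{Wronskians and Frobenius eigenvalues}

\subsection{The volume of a lattice}

Fix a rational number $0<s<\sigma$ and put
\[
\beta=(p-1)s<1,\qquad\kappa=\frac{r(r-1)}2,\qquad
\nu=\begin{cases}(r-1)/2&\text{in (A)},\\ r&\text{in (B)}.\end{cases}
\]
We define a norm on $\det M_{ps}$ by $|W|=|W^{\otimes N}/\varepsilon|^{1/N}$. It
satisfies $|\varphi^*W|(\xi)=|W|(\varphi(\xi))$. For $\xi\in\Sigma_s$ and an
$\cO_\xi$-lattice $\Lambda$ in $M_\xi=M_s\otimes K_\xi$, let $\vol\Lambda$ be the
norm of the exterior product of a basis.

\begin{lm}\label{lmvol}
Let $\xi\in\Sigma_s$ and let $S\subset M_s$ be a finite set such that
$\Lambda=\cO_\xi\cdot\Z_p[\theta]S$ spans $M_\xi$. Then $\Lambda$ is a lattice, and
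there are $m_0,\dots,m_{r-1}\in S$ and multi-indices with $|\alpha_i|\le i$ such that
\[
\vol\Lambda\le p^{\,r\nu-\kappa}\,
|\theta^{\alpha_0}m_0\wedge\dots\wedge\theta^{\alpha_{r-1}}m_{r-1}|(\xi).
\]
\end{lm}

\begin{proof}
The module $\Lambda$ is bounded by Proposition \ref{prext}, so it is a lattice.
Let $\pi$ be a uniformizer. We use the following observation.

$(*)$ Let a lattice $\Lambda'$ be stable under some additive operators $\partial$,
and be generated by the words in them applied to $S$. Assume that
$\partial(gw)-g\partial w\in\cO_\xi w+\pi\Lambda'$ for $g\in\cO_\xi$ and
$w\in\Lambda'$. Then $\Lambda'$ has a basis $w_0,\dots,w_{r-1}$ where $w_i$ is
a word of length $\le i$ applied to an element of $S$.

Indeed, let $F_i\subset\Lambda'/\pi\Lambda'$ be spanned by the words of length
$\le i$, and $F_{-1}=0$. Then $\partial F_i\subset F_{i+1}$. If $F_i=F_{i+1}$, this
subspace is stable and contains $S$, so it is everything. Hence
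$\dim F_i\ge i+1$ for $i<r$.

In (A), the $\theta_j$ preserve $\cO_\xi$, and $(*)$ applies to $\Lambda$.
Since $r\nu=\kappa$, the lemma follows.

In (B), we use the notation of \eqref{eqdvr}. Note that $|\tau|^{-p}<p$.
By transversality, $\theta_1f_i$ is a unit in $R$. Consider the operators
\[
\tau\theta_1,\qquad
\eta_j=\theta_j-\frac{\theta_jf_i}{\theta_1f_i}\theta_1\quad(j\ge2),\qquad
\Theta=\theta_1(\theta_1-1)\cdots(\theta_1-p+1),
\]
and let $\Lambda^\sharp$ be the $\cO_\xi$-module generated by the words in them
applied to $S$. They belong to the ring $R\cdot\Z_p[\theta]$, so
$\Lambda^\sharp\subset\Lambda$. This ring is spanned over $R$ by the ordered
monomials $\eta^\alpha\theta_1^l$, hence by the $\eta^\alpha\theta_1^l\Theta^{l'}$
with $l<p$. Therefore
\begin{equation}\label{eqsharp}
\Lambda\subset\tau^{-(p-1)}\Lambda^\sharp .
\end{equation}

We check that $(*)$ applies to $\Lambda^\sharp$. The derivations $\eta_j$ kill
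$f_i$ and $y$, and $\tau\theta_jy=-y^2\theta_jf_i$. So the $\eta_j$ and the
$\tau\theta_j$ preserve $\cO_\xi$, and $\Lambda^\sharp$ is stable under $\eta_j$ and
$\tau\theta_1$. The substitution $x_1\mapsto x_1(1+\tau T)$ multiplies $f_i$ by an
element of $1+yT\,R[T]$. It thus defines a homomorphism $\cO_\xi\to\cO_\xi[[T]]$,
which means that $\tau^l\binom{\theta_1}l$ preserves $\cO_\xi$. By the Leibniz rule,
\[
\Theta(gw)-g\Theta w=\sum_{l=1}^p\frac{p!}{(p-l)!}\binom{\theta_1}l(g)\cdot
\prod_{j=0}^{p-l-1}(\theta_1-j)\,w\ \in\ p\tau^{-p}\Lambda^\sharp\subset\pi\Lambda^\sharp
\]
for $g\in\cO_\xi$ and $w\in\Lambda^\sharp$. Hence $\Theta$ preserves
$\Lambda^\sharp$ and is linear modulo $\pi$.

Let $\Lambda^\flat$ be the lattice generated by the $(\tau\theta)^\alpha S$. Each
of the operators $\tau\theta_1,\eta_j,\Theta$ maps it into $\tau^{-p}\Lambda^\flat$.
By $(*)$ for $\Lambda^\sharp$, we get
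$\vol\Lambda^\sharp\le|\tau|^{-p\kappa}\vol\Lambda^\flat$. With \eqref{eqsharp},
this gives $\vol\Lambda\le p^{r+\kappa}\vol\Lambda^\flat$. We conclude by $(*)$ for
$\Lambda^\flat$ and the operators $\tau\theta_j$, since $|\tau|<1$ and
$r+\kappa=r\nu-\kappa$.
\end{proof}

\subsection{An estimate for the Dwork operator}

Let $E\subset M$ be a non-zero finite-dimensional $K$-subspace with $\psi E=E$.
We give it a finite decreasing filtration indexed by $\Q$.

In (A), let $J_t$ be the ideal generated by the monomials $x^u$ with
$\sum u_j/d_j\ge t$, and put $\Fil^tE=E\cap J_tM$. In (B), we assume given
$I\subset\{1,\dots,n\}$ such that the elements of $E$ vanish on $x_j=0$ for
$j\in I$. We put $\Fil^tE=E$ for $t\le|I|/\delta$ and $\Fil^tE=0$ otherwise.
In both cases, put $t(E)=\sum_tt\cdot\dim{\rm gr}^tE$.

\begin{pr}\label{prmain}
We have $v(\det(\psi\mid E))\ge t(E)-\nu\dim E$.
\end{pr}

\begin{proof}
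By Proposition \ref{prext} and \eqref{eqpsi}, $\psi$ maps $M_{s/p^e}$ to
$M_{s/p^{e-1}}$ for $e\ge0$. Hence $E\subset M_{ps}$. Put
\[
\mu=\frac{\beta\,t(E)-v(\det(\psi\mid E))}{\dim E}.
\]
It suffices to prove $\mu\le\nu$, because $\beta\to1$ as $s\to\sigma$.

\emph{The Schwarz lemma.} Let $m_i\in\Fil^{t_i}E$ for $0\le i<r$ and
$W=\bigwedge_i\theta^{\alpha_i}m_i$. We show that
\begin{equation}\label{eqSch}
p^{\beta\sum t_i}|W|(\xi)\le\sup_{X_{ps}}|W|\qquad\text{for }\xi\in\Sigma_s.
\end{equation}
In (A), the $\theta_j$ preserve $J_tM$. So $W^{\otimes N}/\varepsilon$ is a power
series in the ideal $J_{N\sum t_i}$, and it suffices to compare its Gauss norms.
In (B), we may take $t_i=|I|/\delta$, and $W$ vanishes to order at least $r$ on
$x_j=0$ for $j\in I$. Choose $e$ such that $g=\prod f_i^{ec_i/\delta}$ is a
polynomial; its degree is $e$. The function
$(W^{\otimes N}/\varepsilon)^e\prod_{j\in I}(g/x_j^e)^{Nr}$ is regular on $X_{ps}$,
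so its absolute value at $\xi$ is at most its maximum on $\Sigma_{ps}$. Since
$|g/x_j^e|=p^{-et/\delta}$ on $\Sigma_t$, we obtain \eqref{eqSch}.

\emph{A submodule of $E$.} The following construction is modelled on Laffaille's
strongly divisible lattices \cite{Lf}. For a finitely generated $\cO_K$-submodule
$L\subset E$, put
\[
L^+=\sum_tp^{-\beta t}(L\cap\Fil^tE),\qquad G(L)=p^\mu\psi(L^+),
\]
where $t$ runs over the jumps of the filtration. The operation $G$ preserves
inclusions. By the choice of $\mu$, it preserves the volumes of lattices of $E$.
We claim that there is $L\ne0$ with
\begin{equation}\label{eqL}
L\subset p^\mu\psi(L^+).
\end{equation}
Take a lattice $L_0$ and put $L_{i+1}=L_0\cap G(L_i)$. This sequence of lattices
decreases. Let $L$ be its intersection. By compactness,
$G(L)=\bigcap G(L_i)\supset L$. If $L$ were $0$, the $L_i$ would shrink to $0$, and
we would have $L_{i+1}=G(L_i)$ for large $i$. Their volumes would then be
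constant, which is absurd.

\emph{The lattices at the boundary.} Choose a finite set $S$ generating $L^+$ and
consisting of elements $p^{-\beta t}m$ with $m\in L\cap\Fil^tE$. For
$\xi\in\Sigma_s$, put $\Lambda_\xi=\cO_\xi\cdot\Z_p[\theta]S$. It is finitely
generated, hence closed. By Proposition \ref{prext}.2, it contains
$\theta^\alpha{\rm Av}(L^+)$ for all $\alpha$. By \eqref{eqth}, \eqref{eqpsi} and
\eqref{eqL}, it follows that
\begin{equation}\label{eqincl}
\varphi^*(\theta^\alpha m)\in p^{\,\mu-|\alpha|}\Lambda_\xi\qquad\text{for }m\in L.
\end{equation}

Let $M'\subset M$ be the saturation of the submodule generated by $\Z_p[\theta]L$.
The $\theta_j$ generically span the tangent bundle, so $M'$ is stable under the
connection. Hence $M'$ and $M/M'$ are projective. By \eqref{eqincl}, Frobenius
maps $\varphi^*M'$ into $M'$. It is an isomorphism onto $M'$, as one sees by
comparing the ranks around the cycle of copies. So $M'$ is a non-zero
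sub-$F$-isocrystal, and $M'=M$ by the irreducibility in Theorem \ref{thmKe}.
Therefore $\Lambda_\xi$ spans $M_\xi$ for every $\xi$.

\emph{Conclusion.} Choose $\xi\in\Sigma_s$ with $V=\vol\Lambda_\xi>0$ maximal.
Lemma \ref{lmvol} gives $m_i\in L\cap\Fil^{t_i}E$ and
$W=\bigwedge\theta^{\alpha_i}m_i$ with $\sum|\alpha_i|\le\kappa$ and
$V\le p^{r\nu-\kappa}p^{\beta\sum t_i}|W|(\xi)$. By \eqref{eqSch}, the surjectivity
of $\varphi\colon X_s\to X_{ps}$ and \eqref{eqincl},
\[
V\le p^{r\nu-\kappa}\sup_{X_{ps}}|W|
=p^{r\nu-\kappa}\max_{\xi'\in\Sigma_s}|\varphi^*W|(\xi')
\le p^{r\nu-\kappa}\,p^{\kappa-r\mu}\,V .
\]
Hence $\mu\le\nu$.
\end{proof}

\subsection{Divisibility of the eigenvalues}

We no longer assume that $\F$ is irreducible.

\begin{thm}\label{thmA}
Let $\F$ be a non-negative sheaf of rank $r$ on $\bA^n_k$, $n\ge1$, of degree at
most $(d_1,\dots,d_n)$.

{\rm 1.} Every reciprocal zero or pole $\alpha$ of $L(\bA^n,\F,T)$ satisfies
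\[
v_q(\alpha)\ge\sum_{j=1}^n\frac1{d_j}-\frac{r-1}2 .
\]

{\rm 2.} The series $C(\F,T)$ of \eqref{eqC} is entire. Its Newton polygon for
$v_q$ lies on or above the polygon with slopes
\[
\sum_{j=1}^n\frac{u_j}{d_j}-\frac{r-1}2,\qquad u\in\Z_{\ge0}^n,
\]
each $u$ being counted $r$ times.

{\rm 3.} If all $d_j$ equal $d$, then every eigenvalue $\alpha$ of Frobenius on
every $H^i_c(\bA^n_{\bar k},\F)$ satisfies $v_q(\alpha)\ge n/d-(r-1)/2$.
\end{thm}

\begin{proof}
For 1 and 2, both series are multiplicative in exact sequences, and a twist by
$b^{\deg}$ with $v(b)\ge0$ does not decrease the valuations. So we may assume that
we are in case (A).

1. Take $I$, $m$ and $\lambda$ as in Lemma \ref{lmtr}.1. Then $m$ is divisible by
$\prod_{j\in I}x_j$. Proposition \ref{prmain} for $E=Km$ gives
$v(\lambda)\ge\sum_{j\in I}1/d_j-\nu$. Since $d_j\ge1$, the assertion follows.

2. By Lemma \ref{lmtr}.2, $C(\F,T^a)=\det(1-T\psi)$ is entire. Let $E$ be a stable
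subspace of dimension $b$ on which $\psi$ has its $b$ eigenvalues of smallest
valuation. We have
\[
\dim E/\Fil^tE\le\dim M/J_tM=ar\cdot\#\{u:\textstyle\sum u_j/d_j<t\}.
\]
So $t(E)$ is at least the sum of the $b$ smallest of the numbers $\sum u_j/d_j$, each
$u$ counted $ar$ times. We apply Proposition \ref{prmain} with $b$ a multiple of $a$
and divide by $a$.

3. We argue by induction on $n$, as in \cite{EKa}. The group $H^i_c$ vanishes for
$i<n$. An eigenvalue on $H^n_c$ is either a reciprocal zero or pole of the
$L$-function, or an eigenvalue on some $H^i_c$ with $i>n$. So by 1, it suffices to
treat $i>n$. If $n=1$, the eigenvalues on $H^2_c$ are $q$ times those of the largest
geometrically constant quotient of $\F$, and they have $v_q\ge1$.

Let $n\ge2$. Extend $k$ so that the constituents of $\F$ are geometrically
irreducible and a sufficiently general hyperplane $Z$ is defined over $k$.
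By Bertini's theorem, applied to the covering given by the finite Frattini
quotient of the geometric monodromy group, the constituents remain irreducible
on $Z$. So $\F|_Z$ is non-negative, and it has degree at most $d$. By the weak
Lefschetz theorem \cite[Corollary 3.4.1]{Ka3} and duality, the Gysin map
$H^{i-2}_c(Z_{\bar k},\F)(-1)\to H^i_c(\bA^n_{\bar k},\F)$ is surjective for $i>n$.
We conclude by $1+(n-1)/d\ge n/d$.
\end{proof}

\begin{cor}\label{corAK}
Let $\F$ be a non-negative sheaf of rank $r$ and degree at most $d$ on $\bA^n_k$.
Let $Z\subset\bA^n$ be defined by polynomials $g_1,\dots,g_m$ of degrees
$e_1,\dots,e_m\le d$. Then
\[
v_q\Bigl(\sum_{x\in Z(k)}\Tr({\rm Frob}_x,\F)\Bigr)\ge
\frac{n-\sum e_i}d-\frac{r-1}2 .
\]
\end{cor}

For the constant sheaf, this is the bound of Ax and Katz before rounding up.

\begin{proof}
By increasing $d$ and passing to the limit, we may assume $d>e_i$ for all $i$. The
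sheaf $\F\otimes{\mathcal L}(\sum y_ig_i)$ on $\bA^{n+m}$ is non-negative. It has
degree at most $(d,\dots,d,d/(d-e_1),\dots,d/(d-e_m))$. Indeed, on a curve with
$\deg x_j\le h/d$ and $\deg y_i\le h(d-e_i)/d$, we have $\deg y_ig_i\le h$.
The sum of its traces over $k^{n+m}$ is $q^m$ times the sum in the statement.
We apply Theorem \ref{thmA}.1.
\end{proof}

\begin{thm}\label{thmB}
Let $\F$ be a non-negative sheaf of rank $r$ on $U=\bP^n_k\setminus D$, with
conductor at most a divisor of degree $\delta$. Then every eigenvalue $\alpha$ of
Frobenius on every $H^i_c(U_{\bar k},\F)$ satisfies
\[
v_q(\alpha)\ge\frac n\delta-r .
\]
\end{thm}

\begin{proof}
We may extend $k$, choose coordinates, pass to a constituent and twist. So we may
assume that we are in case (B). For a reciprocal zero or pole $\alpha$ of the
$L$-function, Lemma \ref{lmtr}.1 and Proposition \ref{prmain} give
\[
v_q(\alpha)\ge n-|I|+|I|/\delta-r\ge n/\delta-r .
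\]
A general line in a general hyperplane belongs to ${\mathbf G}$. Hence the
restriction of $\F$ to a general hyperplane has conductor at most a divisor of the
same degree $\delta$. Since $U$ is affine, the induction in the proof of
Theorem \ref{thmA}.3 applies without change.
\end{proof}

\begin{cor}\label{corCW}
Let $V\to\bA^n_k$ be a finite \'etale Galois covering with group $G$. Assume that
the sheaf of the regular representation has degree at most $d$, and let $r$ be the
largest degree of an irreducible character of $G$. For a conjugacy class $C$, let
$N_C$ be the number of points of $k^n$ with Frobenius in $C$. Then the integers
$\#V(k)$ and $|G|\cdot N_C$ have $v_q\ge n/d-(r-1)/2$. In particular, $p$ divides
$\#V(k)$ if $n>d(r-1)/2$.

For a covering of $\bP^n\setminus D$ with conductor at most a divisor of degree
$\delta$, the same holds with the bound $n/\delta-r$.
\end{cor}

\begin{proof}
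Let $S_\chi$ be the sum of $\chi({\rm Frob}_x)$ over the rational points, for an
irreducible character $\chi$. Then $\#V(k)=\sum\chi(1)S_\chi$ and
$|G|\,N_C=|C|\sum\chi(C^{-1})S_\chi$. We apply Theorem \ref{thmA} or \ref{thmB}
to each $\chi$.
\end{proof}

\begin{ex}\label{exsharp}
{\rm
1. Let $d\ge2$ divide $n$. Split the variables into $n/d$ blocks of size $d$, and
let $f$ be the sum of the products of the blocks. The sum of the traces of
${\mathcal L}(f)$ is $\bigl(q^d-q(q-1)^{d-1}\bigr)^{n/d}$, of valuation exactly
$n/d$. So Theorem \ref{thmA}.3 is sharp for $r=1$. If $p$ divides $d$, the break on
a general line is at most $d-1$, so we may take $\delta=d$. Thus the term
$n/\delta$ in Theorem \ref{thmB} is also attained.

2. Let $q=p\equiv1\bmod3$, and let ${\mathcal G}$ be the Airy sheaf on $\bA^1$, with
stalk $H^1_c(\bA^1_{\bar k},{\mathcal L}(x^3+tx))$ at $t$. It has rank $2$, breaks
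$3/2$, determinant $\overline\Q_\ell(-1)$ and geometric monodromy group $SL_2$
\cite{Ka2}. Its eigenvalues at $t=0$ are cubic Gauss sums up to sign, of valuations
$1/3$ and $2/3$. The twist $\F$ of ${\rm Sym}^{r-1}{\mathcal G}$ by $p^{-(r-1)/2}$ is
irreducible with trivial determinant, and its trace at $0$ has valuation $-(r-1)/6$.
The sums of the traces of the sheaves $\F\otimes{\mathcal L}(yt)$, $y\in k$, add up
to $p$ times this trace. So one of these sums has valuation at most $1-(r-1)/6$,
although all these sheaves have degree at most $3/2$. Hence the loss in
Theorem \ref{thmA} must grow linearly with $r$.
}
\end{ex}

\end{document}
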